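\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ze}{\zeta}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\hL}{\hat L}
\newcommand{\sK}{\mathsf K}
\newcommand{\sk}{\mathsf k}
\newcommand{\sE}{\mathsf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
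\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The $tt^\ast$ structure of Fano manifolds]{The $tt^\ast$ structure of the quantum cohomology of Fano manifolds from the viewpoint of periodic monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{intro}

The small quantum cohomology of a Fano manifold is expected to give a solution of the $tt^\ast$ equations which is smooth and positive definite for all values of the K\"ahler parameters. This prediction goes back to S. Cecotti and C. Vafa (\cite{CeVa91}, \cite{CeVa92}). We shall prove it, with the real structure defined by the Gamma class, in the following two situations:

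\noindent(i) for every Fano manifold which admits a $\C^\ast$-action with finitely many fixed points (Theorem \ref{main});

\noindent(ii) for the ambient cohomology of the general fibre of any morphism from such a manifold to a projective variety (Theorem \ref{fibre}).

\noindent The first class contains every Fano manifold on which a reductive group has finitely many orbits. The members of the second class need have no symmetries at all. For example, let $Y$ be any projective manifold with a $\C^\ast$-action with finitely many fixed points. Then (ii) covers every smooth complete intersection of base point free divisors $D_i$ in $Y$ for which $-K_Y-\sum D_i$ is ample, as well as many zero loci of bundles of higher rank (Corollary \ref{zero}). For an arbitrary Fano manifold the prediction remains open.

In the terminology of C. Hertling (\cite{He03}), the assertion is that a certain TERP structure is pure and polarized everywhere. Its real structure was introduced by H. Iritani (\cite{Ir09a}) and by Katzarkov, Kontsevich and Pantev (\cite{KKP08}), and Iritani (\cite{Ir09b}) proved the assertion near the large radius limit. Global results have come from two sources. One is the analysis of a particular equation. Dorfmeister, Guest and Rossman (\cite{DGR10}) expressed the case of $\C P^1$ as the global existence of an Iwasawa factorization, which they deduced from the theory of the third Painlev\'e equation. Projective spaces and Grassmannians have been treated by means of the Toda equations (\cite{GuLi14}, \cite{GIL15}, \cite{Mo14}, \cite{Gu21}). The other source is the Hodge theory of a mirror Landau-Ginzburg model, combined with a theorem of C. Sabbah (\cite{Sa08}). This applies to toric manifolds (\cite{Ir09a}, \cite{ReSe15}). It was extended to the ambient cohomology of nef toric complete intersections by Reichelt and Sevenheck (\cite{ReSe20}), and theirs is the published result closest to ours.

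Our argument uses neither a mirror nor the value of any Gromov-Witten invariant. It starts from a physical observation of Cecotti, Gaiotto and Vafa (\cite{CGV14}; see also \cite{FeZh24}): in the presence of a circle symmetry, the $tt^\ast$ metric should be the value at one point of a monopole on $\C\times S^1$. The coordinate on $\C$ is the equivariant parameter. We construct the twistor data of this monopole from equivariant quantum cohomology. Enlarging the problem in this way makes it easier, for the following reason. When the manifold is Fano, a large equivariant parameter has the same effect as a large radius. The monopole is therefore regular near infinity \emph{for every value of the K\"ahler parameters}. We show that it is regular everywhere at large radius, and the maximum principle then prevents a singularity from ever appearing.

Section \ref{loops} reviews the loop group formalism, and section \ref{qcoh} constructs the twistor data. The main tool there is a version, for fractional cocharacters, of the shift operators of \cite{BMO11}, \cite{Ir17}. The theorems are proved in sections \ref{first}--\ref{third}. In section \ref{comments} we return to $\C P^1$ and explain the appearance of Euler's constant in \cite{DGR10}.

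\section{Positive loops and monopoles}\label{loops}

The material in this section is standard. We include it in order to fix conventions.

\medskip
\noindent{\em Positive loops}

By a loop we mean a holomorphic map from a neighbourhood of the annulus $\A=\{\frac12\le|\la|\le2\}$ to $GL_N\C$. Those which extend holomorphically and invertibly over the unit disk form the group $\La_+$. We write $\dagger$ for the Hermitian adjoint, and put
\[
G^\ast(\la)=G(-1/\bar\la)^\dagger .
\]
A loop $G=G^\ast$ is called \emph{pure} if it lies in the big cell of the Birkhoff decomposition (\cite{PrSe86}, chapter 8), that is, if the vector bundle on $\P^1$ with transition function $G$ is trivial. In this case there is a unique factorization
\begin{equation}\label{birk}
G=P^\ast hP,\qquad P\in\La_+,\quad P(0)=I,
\end{equation}
where $h$ is a constant nondegenerate Hermitian matrix. We call $G$ \emph{positive} if in addition $h>0$. Equivalently, $G=B^\ast B$ for some $B\in\La_+$.

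Both conditions are open, and $P,h$ depend smoothly on $G$. In particular, $G=G^\ast$ is positive if it is sufficiently close to $I$ on $\A$. If $G$ is positive and $S\in\La_+$, then $S^\ast GS$ is positive.

\medskip
\noindent{\em The twistor construction}

For a function of two variables we put $G^\ast(s,\la)=G(\bar s,-1/\bar\la)^\dagger$. Let $G=G^\ast$ be a holomorphic map $\C\times\C^\ast\to GL_N\C$. Each point $x=(w,\ka)\in\C\times\R$ gives a function $s_x=s_x^\ast$ and a loop $G_x=G_x^\ast$, namely
\begin{equation}\label{line}
s_x(\la)=w/\la+\ka-\bar w\la,\qquad G_x(\la)=G(s_x(\la),\la).
\end{equation}
The next lemma is the construction of Ward and Hitchin (\cite{Wa77}, \cite{Hi82}). Equation (\ref{yang}) is the Bogomolny equation for monopoles, written in a complex gauge.

\begin{lemma}\label{ward}
Suppose that $G_x=P^\ast hP$ is positive for all $x$ in some open set. Then, on this set,
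\begin{gather}
(\pa_{\bar w}+\la\pa_\ka)P=-\la h^{-1}h_\ka P,\qquad
(\pa_\ka-\la\pa_w)P=\la h^{-1}h_wP,\label{lax}\\
(h^{-1}h_w)_{\bar w}+(h^{-1}h_\ka)_\ka=0.\label{yang}
\end{gather}
The functions $\log\tr h$ and $\log\tr h^{-1}$ are subharmonic for $\Delta=\pa_w\pa_{\bar w}+\pa_\ka^2$. So is $\tr\,(h^{-1}\pa_eh)^2$, for any constant real vector field $\pa_e$.
\end{lemma}

\begin{proof}
Let $V$ be either of the vector fields in (\ref{lax}). As $Vs_x=0$, we have
\[
(P^\ast h)^{-1}V(P^\ast h)=-(VP)P^{-1}.
\]
The right hand side is holomorphic in the disk and vanishes at $\la=0$. The left hand side is holomorphic outside the disk, with at most a simple pole at $\infty$. Both sides are therefore constant multiples of $\la$, and the behaviour at $\infty$ gives (\ref{lax}). Writing $P=I+\la P_1+\cdots$, we obtain $(P_1)_{\bar w}=-h^{-1}h_\ka$ and $(P_1)_\ka=h^{-1}h_w$, whence (\ref{yang}).

If we put $\ka=v+\bar v$, then (\ref{yang}) is the Hermitian-Yang-Mills equation on the trivial bundle over a domain in $\C^2$. For any two solutions, $\log\tr(h_1^{-1}h_2)$ is subharmonic (\cite{Do85}; \cite{Si88}, Lemma 3.1). Taking one of them to be $I$ gives the first two functions. For the third, take $h_1=h(x)$ and $h_2=h(x+\eps e)$. Then
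\[
\eps^{-2}\bigl(\tr h_1^{-1}h_2+\tr h_2^{-1}h_1-2N\bigr)
\]
is subharmonic, and tends locally uniformly to $\tr\,(h^{-1}\pa_eh)^2$ as $\eps\to0$.
\end{proof}

\section{Quantum cohomology}\label{qcoh}

Let $X$ be a Fano manifold of dimension $n$, on which $T=\C^\ast$ acts with $N<\infty$ fixed points. By \cite{BB73}, the cohomology of $X$ is spanned by algebraic cycles. The \emph{degree} of a class will mean half of its usual degree. Let $\phi_1,\dots,\phi_N$ be a real basis of $H^\ast(X)$, with degrees $d_1,\dots,d_N$.

\medskip
\noindent{\em The loop defined by the Gamma class}

The Dubrovin connection is $d+\frac1\la\,dt\,\circ_t$, where $t\in H^2(X;\C)$. The canonical solution of $L^{-1}dL=\frac1\la\,dt\,\circ_t$ is $L=e^{t/\la}L_0$, where
\begin{equation}\label{Lzero}
\int_X(L_0\al)\be=\int_X\al\be+\sum_{d\ne0}e^{\langle t,d\rangle}
\Bigl\langle\al,\frac{\be}{\la-\psi}\Bigr\rangle_{0,2,d}.
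\end{equation}
As $X$ is Fano, this converges for all $t$ and all $\la\ne0$. Let $\de_1,\dots,\de_n$ be the Chern roots of $X$, and define
\begin{equation}\label{Kdef}
\sK_{ij}=(-\la)^n(-\la^{-2})^{d_i}\int_X\phi_i\phi_j
\prod_{k}\frac{\Ga(1-\de_k/\la)}{\Ga(1+\de_k/\la)},
\qquad G^t=L^\ast\sK L.
\end{equation}
The conjugation which defines the Gamma real structure in \cite{Ir09b} is given, for $|\la|=1$, by
\[
\ka_{\mathcal H}(f)=\la^n\prod_k\frac{\Ga(1+\de_k/\la)}{\Ga(1-\de_k/\la)}\ (-\la^{-2})^{\deg}\bar f .
\]
The loop $G^t$ is the Gram matrix of the columns of $L$ with respect to the form $\int_X\ka_{\mathcal H}(f)(-\la)\,g(\la)$. Thus \emph{the $tt^\ast$ structure is pure and polarized at $t$ if and only if $G^t$ is positive}, and then $h$ in (\ref{birk}) is the $tt^\ast$ metric. For $\C P^1$ we obtain
\[
\sK=-\begin{pmatrix}4\ga&\la\\-1/\la&0\end{pmatrix},
\]
where $\ga$ is Euler's constant. In this case $G^t=B^\ast B$ is equivalent to the Iwasawa factorization of \cite{DGR10} with $a=4\ga$.

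\medskip
\noindent{\em The equivariant loop}

Let $H_T^\ast(\mathrm{pt})=\C[m]$, and put $s=m/\la$. We lift the $\phi_j$ to a real homogeneous basis of $H^\ast_T(X)$. The matrix of their restrictions to the fixed points $p$ is
\[
\Phi(m)=(\phi_j|_p)_{p,j}=\Phi(1)\diag(m^{d_j}),
\]
and $\Phi(1)$ is real and invertible. In a formula attached to $p$, the symbols $\sum_a$ and $\prod_a$ run over the weights $a\in\Z-\{0\}$ of $T_pX$. We put $c_p=\sum_aa$, so that $c_1^T(X)|_p=c_pm$. Let $A$ be a positive common multiple of all the weights and all the nonzero differences $c_p-c_{p'}$, and let $\Xi=\frac1A\Z$.

\emph{From now until the end of section \ref{second} we fix $\tau\in H^2_T(X;\C)$.} We consider the ray $t=\tau+c_1^T(X)\log r$, $r>0$. Then $t|_p=t_pm$, where $t_p=\tau_p+c_p\log r$. Constants may depend on $X$ and $\tau$.

We read (\ref{Lzero}) and (\ref{Kdef}) equivariantly, and put
\[
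J=\Phi L_0\Phi^{-1},\qquad \hL=\Phi L=\diag(e^{st_p})\,J\,\Phi .
\]
By the localization formula, the equivariant version of $G^t$ is
\begin{equation}\label{Gdef}
G(s,\la)=\hL^\ast\,\sk\,\hL,\qquad
\sk=\diag(\sk_p),\quad \sk_p=\prod_a\frac{\Ga(-as)}{\Ga(1+as)}.
\end{equation}
Here, and whenever we apply $\ast$, the independent variables are $s$ and $\la$.

The matrix $J=\sum_kr^kJ_k$ is homogeneous of degree $0$ in $(r,m,\la)$, and $J_0=I$. Put $m=1$. Quantum multiplication by $c_1^T(X)$ is then a \emph{polynomial} $\diag(c_p)+\sum_{i\ge1}r^iC_i$ in the fixed point basis, and the differential equation for $L$ becomes
\begin{equation}\label{rec}
(k\la+c_p-c_{p'})(J_k)_{pp'}=\sum_{i\ge1}(J_{k-i}C_i)_{pp'}.
\end{equation}

\begin{lemma}\label{wkb}
(a) The series $J^{\pm1}$ converge for all $r$, locally uniformly for $\la\ne0$, $s\notin\Xi$. If $|r|\le|m|$, $|s|\ge1$ and $\operatorname{dist}(s,\Xi)\ge\frac1{2A}$, then $\|J^{\pm1}\|\le e^{C|s|^2}$.

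\noindent(b) There are convergent power series $u_p$ with $u_p(0)=0$, and $\eps_0>0$, such that
\[
J=\diag\bigl(e^{su_p(r/m)}\bigr)R,\qquad\|R-I\|\le\tfrac12,
\]
whenever $|r/m|\le\eps_0$ and $|\Im s|\ge|s|/10>0$.
\end{lemma}

\begin{proof}
We may take $m=1$, $\la=1/s$. We use the maximum row sum norm. Suppose that
\begin{equation}\label{denom}
|j\la+c_p-c_{p'}|\ge j/\mu\quad\text{for $1\le j\le k$ and all $p,p'$}.
\end{equation}
By (\ref{rec}), $J$ is then majorized up to order $k$ by $\exp(\mu\sum_i\|C_i\|r^i/i)$. The same is true of $J^{-1}$, which satisfies a similar recursion. For $s\notin\Xi$ there is a locally bounded $\mu$ which serves for all $k$. Under the further hypotheses of (a), the number $|j+(c_p-c_{p'})s|$ is always at least $\frac1{2A}$, and it is at least $j/2$ when $j\ge C|s|$. So we may take $\mu=C|s|^2$. This proves (a).

The factorization in (b) is well known as an identity of formal series (\cite{Gi98}). We recall the argument. Choose a class $\phi$ whose values at the fixed points are distinct, and deform $t$ formally to $t+y\phi$ in big quantum cohomology. For $p\ne p'$, the operator $\la\pa_y+\phi|_p-\phi|_{p'}$ is invertible on $\C[[y,\la]]$. Hence the equation in the $y$-direction can be diagonalized, order by order in $r$, by a gauge transformation $R=I+O(r)$ with entries in $\C[[r,y,\la]]$. By flatness and the same invertibility, the equation in the $r$-direction becomes diagonal too. Put $y=0$. Then $JR^{-1}$ is the exponential of $1/\la$ times a diagonal matrix over $\C[[r,\la]]$. After absorbing the regular part into $R$, we have $J=e^{u(r)/\la}R$, where $u=\diag(u_p)$ and each coefficient $R_k(\la)$ is a rational function regular at $\la=0$.

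Putting $\la=0$ in the equation for $R$, we see that $c_p+ru_p'(r)$ is an eigenvalue of $\diag(c_p)+\sum r^iC_i$. It is thus an algebraic power series, so $u_p$ converges absolutely at some $r_1>0$. Now (\ref{denom}) holds with $\mu=10/|\la|$ in the sectors $|\Im\la|\ge|\la|/10$, and also for $0<|\la|\le\frac1{2k}$. In both regions, therefore, $R=e^{-u/\la}J$ satisfies
\[
\|R_k(\la)\|\le r_1^{-k}e^{C/|\la|}.
\]
For $|\la|\ge\frac1{2k}$ this is at most $r_1^{-k}e^{2Ck}$. The same bound holds on the disk $|\la|\le\frac1{2k}$ by the maximum principle, since $R_k$ is holomorphic there. Hence it holds throughout the sectors, and (b) follows.
\end{proof}

\noindent{\em Fractional shift operators}

The factors in (\ref{Gdef}) have poles at points of $\Xi$. We shall see that these cancel.

Let $\ka\in\R$, and let $F\subseteq X$ be the fixed locus of $e^{2\pi i\ka}\in T$. It is smooth and contains all the points $p$. The weights of $T_pF$ are the $a$ with $a\ka\in\Z$. Define $\Phi_F$ in the same way as $\Phi$, using a basis of $H^\ast_T$ for each component of $F$. Put
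\[
\si=s-\ka,\qquad \nu_a=\lceil a\ka\rceil-a\ka\in[0,1).
\]
The two Bia\l ynicki-Birula decompositions of $F$ show that
\begin{equation}\label{count}
\deg\det\Phi_F=\#\{(p,a):a>0,\ \nu_a=0\}=\#\{(p,a):a<0,\ \nu_a=0\}.
\end{equation}
Applying this with $\ka=1/b$, by descending induction on $b$, we see that the weights $b$ and $-b$ occur equally often in $\bigoplus_pT_pX$.

\begin{proposition}\label{shift}
For each $\ka\in\R$ there is a factorization
\begin{equation}\label{fact}
\hL=\diag\Bigl(e^{\si t_p}\prod_a\la^{\lceil a\ka\rceil}
\frac{\Ga(1+as)}{\Ga(1-\nu_a+a\si)}\Bigr)\ \Phi_F(\si\la)\,M\,S
\end{equation}
and there are $\de_0,\eps>0$, with the following properties.

\noindent(a) For each $r>0$, $S\in GL_N(\C[m,\la])$.

\noindent(b) $M$ is holomorphic and invertible for $|\si|\le\de_0$, $\la\ne0$. As $r\to0$ we have $M=I+O(r^\eps)$, uniformly for $|\si|\le\de_0$, $\la\in\A$.

\noindent(c) If $\ka\in\Z$, then $M$ is $L_0$ with $m$ replaced by $m-\ka\la$.
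\end{proposition}

\begin{proof}
Put $m'=m-\ka\la=\si\la$ and
\[
D=\diag\Bigl(e^{\ka t_p}\prod_aD_a\Bigr),\qquad
D_a=\frac{\prod_{j<0}(am-j\la)}{\prod_{j<a\ka}(am-j\la)},
\]
where $j\in\Z$ and all but finitely many factors cancel. Then (\ref{fact}) says that
\begin{equation}\label{inter}
D\,\Phi(m)\,L_0=\Phi_F(m')\,M\,S.
\end{equation}
For $\ka\in\Z$, this identity, with $M$ as in (c) and $S$ the shift operator, is Theorem 3.14 of \cite{Ir17}. For other rational $\ka$ we repeat the localization argument given there, replacing $\P^1$ by a weighted projective line as in \cite{CCK15}.

Let $\ka=k/b$ in lowest terms, with $b>1$. Consider the orbifold
\[
\cX=[X\times(\C^2-\{0\})/\C^\ast],\qquad
u\cdot(z,v_1,v_2)=(u^kz,uv_1,u^bv_2).
\]
It is fibred over $\P(1,b)$. The fibre over $0=[1:0]$ is $X$, with inclusion $\iota$, and the fibre over $\infty=[0:1]$ is $[X/\mu_b]$. The torus $T\times\C^\ast$ acts on $\cX$, where the second factor scales $v_2$ and has equivariant parameter $\la$. It acts on the two fibres with parameters $m$ and $m'$ respectively. The class $t$ defines a class on $\cX$ through the map $\cX\to[X/T]$.

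Each fixed point $p$ gives a section $\Sigma_p$, with $\langle t,\Sigma_p\rangle=\ka t_p$ and normal bundle $\bigoplus_a\cO(ak)$. The weights of $H^0(\cO(ak))$ are $am-j\la$ with $0\le j\le a\ka$. Those of $H^1(\cO(ak))$ are $am-j\la$ with $a\ka<j<0$. Hence
\begin{equation}\label{edge}
e^{\langle t,\Sigma_p\rangle}\,\frac{e(H^1)}{e(H^0)}=\frac{D_{pp}}{e(T_pF)},
\qquad e(T_pF)=\prod_{\nu_a=0}am'.
\end{equation}

Consider genus zero twisted stable maps to $\cX$ (\cite{AGV08}) which have degree one over $\P(1,b)$ and two markings. The first marking is untwisted. The second lies in the twisted sector through which the $\Sigma_p$ pass at $\infty$; this sector is a copy of $F$. For $\al\in H_T^\ast(X)$ and $\be\in H^\ast_T(F)$ define
\[
\int_F(S\al)\be=\mathrm{const}\cdot\sum_{\Sigma}e^{\langle t,\Sigma\rangle}
\langle\iota_\ast\al,\be\rangle^{\cX}_{0,2,\Sigma},
\]
where $\Sigma$ runs over the classes of such maps. The moduli spaces are proper, so each term is a polynomial in $m,\la$.

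We apply virtual localization (\cite{GrPa99}). A fixed stable map which contributes consists of a section $\Sigma_p$, a map to the fibre over $0$ which carries the first marking, and a map to the fibre over $\infty$ which carries the second. Either of the last two may reduce to the marking itself. The contribution is a product of three factors. The section gives (\ref{edge}). The maps over $0$ give in total $(L_0\al)|_p$, since smoothing the node has weight $\la-\psi$, and the factor $\la$ in $\iota^\ast\iota_\ast\al$ cancels the weight of moving the fibre. For a suitable choice of the constant, the maps over $\infty$ give $(K\be)|_p$, where
\[
K\be=\be+\mathrm{const}'\cdot\sum_{d\ne0}e^{\langle t,d\rangle}
\ev_{1\ast}\frac{\ev_2^\ast\be}{-\la-\psi_1}.
\]
Here $\ev_{1\ast}$ is the virtual push-forward to $F$ from the space of two-pointed twisted maps to $[X/\mu_b]$, and the constants depend only on $b$. Thus (\ref{inter}) holds if we take $M^{-1}$ to be the adjoint of $K$ for the pairing on $F$.

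The rest of the argument applies to all rational $\ka$, integers included. We have $M=I+\sum_{e>0}r^eM_e$, with $e\in\frac1b\Z$. The entries of $M_e$ are homogeneous rational functions of $m',\la$. Their expansions in $1/\la$ have coefficients in $\C[m']$, again by properness. So they are regular at $\si=0$.

By the dimension formula, $S_{ij}$ is homogeneous in $(r,m,\la)$, and its degree is $d_j$ minus a number which depends only on $i$. Its coefficients are polynomials, so only finitely many powers of $r$ occur. Moreover $\det S$ is homogeneous. Its term of lowest order in $r$ is $\det(\Phi_F(m')^{-1}D\,\Phi(m))$. Now $D_aD_{-a}$ equals $\pm m'/m$ if $\nu_a=0$, and $\pm1/(am)$ otherwise. By (\ref{count}) and the symmetry of the weights, which also gives $\sum_pc_p=0$, this lowest term is a nonzero constant. Any higher term would have a polynomial coefficient of negative degree. So $\det S$ is constant, which proves (a). It also shows that $\det M=\det L_0$. The trace of quantum multiplication by $c_1^T(X)$ is linear in $r,m$, so $\det L_0=e^{r\tr C_1/\la}\ne0$.

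By (\ref{inter}), the $M_e$ have no poles on a small disk $|\si|\le\de_0$. By Lemma \ref{wkb}(a), the series $M$ converges absolutely and uniformly on its boundary, for every $r$. The maximum principle now gives (b).

Finally, let $\ka$ be irrational. Choose a rational $\ka'$ in the same component of $\R-\Xi$, with matrices $M',S'$. For both numbers $F=X^T$, and we take $\Phi_F=I$. Put
\[
Q=\diag(e^{(\ka-\ka')t_p}),\qquad S=QS',\qquad M=QM'Q^{-1}.
\]
Then (\ref{inter}) holds, and only the estimate in (b) needs proof. The degree of a line bundle on a twisted curve is determined modulo $\Z$ by its ages at the markings. Hence the exponents of $r$ in row $p$ of $S'$ lie in $\ka'c_p+\Z$. By (\ref{inter}), those in $(M'-I)_{pp'}$ are positive numbers $j+\ka'(c_p-c_{p'})$ with $j\in\Z$. In $M$ they become $j+\ka(c_p-c_{p'})$. These are still positive, because no point of $\Xi$ lies between $\ka$ and $\ka'$.
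\end{proof}

Let $\cA_F\subseteq\C\{\si\}^N$ be the span of the columns of $\Phi_F(\si)$ over the ring of convergent power series. It is a subring containing $\si^n\C\{\si\}^N$. Consequently it contains the vector of restrictions of any equivariant characteristic class on $F$ which is defined by convergent series, evaluated at $m=\si$. An element of $\cA_F$ whose entries do not vanish at $\si=0$ is a unit.

Substituting (\ref{fact}) in (\ref{Gdef}), and using $\Ga(-z)\Ga(1+z)=-\pi/\sin\pi z$, we obtain
\begin{equation}\label{local}
G=S^\ast M^\ast\,\Phi_F^\ast
\diag\Bigl(\frac{r^{2c_p\si}\,\Theta_p(\si)}{\prod_{\nu_a=0}(-a\si)}\Bigr)\Phi_F\,MS,
\end{equation}
where $\Phi_F=\Phi_F(\si\la)$ and
\[
\Theta_p=e^{\si(\tau_p+\bar\tau_p)}\prod_{\nu_a=0}\frac{\Ga(1-a\si)}{\Ga(1+a\si)}
\prod_{\nu_a>0}\frac{\Ga(\nu_a-a\si)}{\Ga(1-\nu_a+a\si)}.
\]
The numbers $\nu_a$ label the eigenbundles of $e^{2\pi i\ka}$ in $TX|_F$. Thus $\Theta$ is a unit of $\cA_F$. It is independent of $r$, and $\Theta_p(0)>0$.

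We shall also need two frames which come from $K$-theory. Let $X_p^+$ and $X_p^-$ be the cells of points which flow to $p$ as $u\in T$ tends to $0$ and to $\infty$ respectively. Let $\sE^\pm_{p'p}(s)$ be the character, at $e^{2\pi is}\in T$, of the $K$-theoretic restriction to $p'$ of the structure sheaf of the closure of $X_p^\pm$. It is a Laurent polynomial in $e^{2\pi is}$. The moment map for $-K_X$ takes the value $c_p$ at $p$, and is strictly monotone along the flow. Hence
\begin{equation}\label{triang}
\begin{gathered}
\sE^\pm_{pp}=\prod_{\pm a<0}(1-e^{-2\pi ias}),\\
\sE^\pm_{p'p}=0\quad\text{unless $p'=p$ or $\pm(c_p-c_{p'})\ge1$}.
\end{gathered}
\end{equation}
Given a branch of $\log\la$, we put $g=\diag\bigl(\la^{c_ps}\prod_a\Ga(1+as)\bigr)$.

\begin{corollary}\label{entire}
(a) $G$ is holomorphic and invertible on $\C\times\C^\ast$, and depends continuously on $r$. Its value at $s=0$ is the non-equivariant loop $G^t$.

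\noindent(b) $G(s,\la)=S^\ast G(s-1,\la)S$ for some $S\in GL_N(\C[m,\la])$.

\noindent(c) The matrices $\hL^{-1}g\,\sE^\pm$ are holomorphic and invertible for all $s\in\C$.
\end{corollary}

\begin{proof}
In (a) and (c), only the real points $s=\ka$ need attention. By the localization formula on $F$, the matrix between $M^\ast$ and $M$ in (\ref{local}) is, up to powers of $-1$ and $\la$ in the rows and columns, the equivariant Poincar\'e pairing of $F$ composed with multiplication by a unit of $\cA_F$. So it is holomorphic and invertible at $\si=0$. Continuity in $r$ is clear for $s\notin\Xi$, and follows everywhere by Cauchy's formula. The value at $s=0$ is given by the case $\ka=0$ of the proposition, and (b) is the case $\ka=1$.

By (\ref{fact}), $g^{-1}\hL$ is the product of $\Phi_F(\si\la)MS$ and the diagonal matrix with entries
\[
e^{\si t_p}\la^{\sum_a\nu_a-c_p\si}\Big/\prod_a\Ga(1-\nu_a+a\si).
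\]
These entries form a unit of $\cA_F$, so the columns of $g^{-1}\hL$ are a basis of $\cA_F$. The columns of $\sE^\pm$ lie in $\cA_F$, as they are linear combinations of Chern characters of eigenbundles on $F$. By (\ref{count}) and (\ref{triang}), $\det\sE^\pm$ and $\det\Phi_F(\si)$ vanish to the same order at $\si=0$. So these columns are a basis too, which proves (c).
\end{proof}

Thus the twistor construction of section \ref{loops} applies to $G$. Along the line (\ref{line}), $m=w+\ka\la-\bar w\la^2$ is a polynomial in $\la$, so each of the matrices $S$ becomes an element of $\La_+$. By (b), the positivity of $G_x$ depends only on the image of $x$ in $\C\times\R/\Z$. Our task is to prove positivity at $x=0$. We shall prove it at every $x$, according to the following plan.

\noindent{\em First step:} We prove that $G_x$ is positive when $r/(1+|w|)$ is small (Theorem \ref{weak}). Near the axis $w=0$ this comes from the Hodge theory of the manifolds $F$. Away from the axis we construct the factorization directly.

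\noindent{\em Second step:} We let $r$ increase, and use the maximum principle on a solid torus (Theorem \ref{main}).

\noindent{\em Third step:} We pass from $X$ to the fibres of a morphism, by letting the volume of the base tend to infinity (Theorem \ref{fibre}).

\section{First step: The monopole at weak coupling}\label{first}

\begin{theorem}\label{weak}
There exists $\eps_1>0$ such that $G_x$ is positive whenever $x=(w,\ka)$ and $0<r\le\eps_1(1+|w|)$.
\end{theorem}

We begin with the model which is obtained from (\ref{local}) by discarding $S$, $M$ and $\Theta$. The operators in the next proof combine those of Carrell and Lieberman (\cite{CaLi73}) and of Witten (\cite{Wi84}).

\begin{lemma}\label{kahler}
Let $F$ be a connected projective manifold on which $T$ acts with finitely many fixed points. Let $c\in H^2_T(F;\R)$ be a lift of a K\"ahler class, with $c|_p=c_pm$. Put
\[
G^F(s,\la)=\Phi_F^\ast\diag\Bigl(\frac{e^{-c_ps}}{\prod(-as)}\Bigr)\Phi_F,
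\qquad\Phi_F=\Phi_F(s\la),
\]
where the product is over the weights of $T_pF$. Then for every $x\in\C\times\R$ we have $G^F_x=B_x^\ast B_x$ with $B_x\in\La_+$. Moreover, on $\A$,
\begin{equation}\label{Bbound}
\|B_x^{\pm1}\|\le Ce^{C|x|},\qquad
\|B_x[\phi_j]B_x^{-1}\|\le C(1+|x|)^{d_j}.
\end{equation}
Here $\phi_j$ is an element of the chosen basis of $H^\ast_T(F)$, of degree $d_j$, and $[\phi_j]$ is the matrix of multiplication by $\phi_j$ at $m=\la s_x(\la)$.
\end{lemma}

\begin{proof}
Let $n'=\dim F$. We use the Cartan model, which consists of the $S^1$-invariant forms with the differential $d+m\iota_\xi$, where $\xi$ is a real multiple of the generating vector field. Represent $c$ by $\om+m\mu$, with $\om$ a K\"ahler form. Represent $\phi_j$ by $\phi_j(m)=\sum_km^k\phi_j^{(k)}$, where $\phi_j^{(k)}$ is real and of type $(d_j-k,d_j-k)$. Equivariant Chern character forms have this shape, and their classes span, because the closures of the cells do.

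Let $\iota,\bar\iota$ be the contractions with $\xi^{1,0},\xi^{0,1}$. On invariant forms, the operators $\bar\pa_m=\bar\pa+m\iota$ and $\pa_m=\pa+m\bar\iota$ anticommute and have square zero. Both annihilate $\phi_j(m)$. The Dolbeault cohomology of $F$ is concentrated in types $(k,k)$, and has the $\phi_j^{(0)}$ as a basis. Filtering by holomorphic degree, we see that the $\phi_j(m)$ are a basis of the cohomology of $\bar\pa_m$, for every $m\in\C$.

Let $\om^\dagger$ be the adjoint of $\om\wedge$, and put $\varepsilon=\bar\pa\mu\wedge$, $\bar\varepsilon=\pa\mu\wedge$. From $\iota\om=-\bar\pa\mu$ we obtain $[\om^\dagger,\varepsilon]=\iota$ and $[\om^\dagger,\bar\varepsilon]=\bar\iota$. The K\"ahler identities are $[\om^\dagger,\bar\pa]=-i\pa^\dagger$ and $[\om^\dagger,\pa]=i\bar\pa^\dagger$. Their commutators with $\mu$ give $\iota=i\bar\varepsilon^\dagger$ and $\bar\iota=-i\varepsilon^\dagger$. Now put $m=w+\ka\la-\bar w\la^2$ and
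\begin{gather*}
\cT_\la=e^{-\la\om^\dagger}e^{-(\ka/2-\bar w\la)\mu},\\
\cD''=\bar\pa+\tfrac\ka2\varepsilon+w\iota,\qquad
\cD'=\pa+\tfrac\ka2\bar\varepsilon+w\bar\iota .
\end{gather*}
The relations above give
\begin{align*}
Q_\la&=\cT_\la\bar\pa_m\cT_\la^{-1}=\cD''+i\la\cD'^\dagger,\\
Q'_\la&=\cT_\la\pa_m\cT_\la^{-1}=\cD'-i\la\cD''^\dagger .
\end{align*}
These two operators anticommute for all $\la$. Hence $\{\cD',\cD''\}=0$ and $\{\cD',\cD'^\dagger\}=\{\cD'',\cD''^\dagger\}$. Call the last operator $\Box$. It is the restriction of an elliptic operator to the invariant forms, and
\[
\{Q_\la,Q_\la^\dagger\}=(1+|\la|^2)\,\Box .
\]
So the space $\ker\Box$, which is independent of $\la$, represents the cohomology of every $Q_\la$. Choose an orthonormal basis of it, and let the $j$-th column of $B_x(\la)$ be the harmonic projection of $\cT_\la\phi_j(m)$. Then $B_x$ is holomorphic and invertible on $\C$.

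Let $\la'=-1/\bar\la$. As $Q'_{\la'}=(i/\bar\la)Q_\la^\dagger$, the form $\cT_{\la'}\phi_i(m(\la'))$ lies in $\ker Q_\la^\dagger$. The form $\cT_\la\phi_j(m(\la))$ lies in $\ker Q_\la$. Their $L^2$ product is therefore that of their harmonic projections, which is $(B_x^\ast B_x)_{ij}$. To compute it we use Weil's formula for the Hodge star $\star$. This says that $e^{\om/\la}e^{-\la\om^\dagger}e^{\om/\la}=(-1)^k\la^{2k-n'}\star$ on forms of type $(k,k)$. For $\al$ of type $(k,k)$ and $\be$ of type $(l,l)$, it follows that
\begin{equation}\label{weil}
\langle e^{-\la'\om^\dagger}\al,e^{-\la\om^\dagger}\be\rangle
=(-\la)^{n'}(-\la^{-2})^k\int_F\bar\al\wedge\be\wedge e^{-\om/\la}.
\end{equation}
The scalar factors in $\cT_{\la'}$ and $\cT_\la$ combine to give $e^{-m\mu/\la}$, and $\overline{m(\la')}=-\la^{-2}m$. Thus
\[
(B_x^\ast B_x)_{ij}=(-\la)^{n'}(-\la^{-2})^{d_i}\int_F\phi_i(m)\,\phi_j(m)\,e^{-(\om+m\mu)/\la}.
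\]
By the localization formula, this is $(G^F_x)_{ij}$.

The bound for $B_x$ is clear from its definition. The matrix $(G^F)^{-1}$ is entire in $s$, and it is $O(e^{C|s|})$ by the explicit formula. This bounds $B_x^{-1}=(G_x^F)^{-1}B_x^\ast$. Finally, $B_x[\phi_j]B_x^{-1}$ is the compression to $\ker\Box$ of the operator $e^{-\la\om^\dagger}(\phi_j(m)\wedge)e^{\la\om^\dagger}$, whose $L^2$ operator norm is at most $C(1+|m|)^{d_j}$.
\end{proof}

\begin{proposition}\label{axis}
There exist $\de,r_0>0$ such that $G_x$ is positive for $|w|\le\de$, $r\le r_0$ and all $\ka$.
\end{proposition}

\begin{proof}
By periodicity and compactness it suffices to treat the points $x=(0,\ka_0)+y$ with $|y|\le\de$, where $\ka_0$ is fixed and $\de$ may depend on it. We use (\ref{local}) for $\ka_0$, with $\si=s_y(\la)$. Put $\ell=-2\log r$.

Apply Lemma \ref{kahler} to each component of $F$, with $c=c_1^T(X)|_F$, at the point $\ell y$. On a component of dimension $n'$ put $B=B_{\ell y}\diag(\ell^{n'/2-d_j})$. We regard $B$ and $B_{\ell y}$ as block diagonal matrices. Write $\Theta=\sum_j\theta_j(\si)\,\phi_j|_{m=\si}$, with $\theta_j$ holomorphic. Since $\Phi_F(\ell\si\la)=\Phi_F(\si\la)\diag(\ell^{d_j})$, formula (\ref{local}) becomes
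\[
G_x=(BS)^\ast\,\tilde M^\ast\,\tilde\Theta\,\tilde M\,(BS),
\]
where
\[
\tilde M=BMB^{-1},\qquad
\tilde\Theta=\sum_j\theta_j(\si)(\ell\la)^{-d_j}B_{\ell y}[\phi_j]B_{\ell y}^{-1}.
\]
Let $\Theta_0$ be the constant matrix which is the positive scalar $\Theta_p(0)$ on the block containing $p$. By (\ref{Bbound}) and Proposition \ref{shift}(b), we have on $\A$
\[
\tilde\Theta=\Theta_0+O(\de+1/\ell),\qquad
\tilde M=I+O(\ell^Ce^{C\de\ell-\eps\ell/2}).
\]
Choose $\de$ small, and then $\ell$ large. The loop $\tilde M^\ast\tilde\Theta\tilde M$ is then close to $\Theta_0$, so it is positive. As $BS\in\La_+$, so is $G_x$.
\end{proof}

Away from the axis we solve a Riemann-Hilbert problem whose jumps are small after a diagonal correction. Problems of this kind occur in \cite{Du93} and \cite{GMN10}, and the diagonal part is the free chiral field of \cite{CGV14}.

\begin{proposition}\label{far}
For each $\de>0$ there exists $\ell_0$ such that $G_x$ is positive whenever $|w|\ge\de$ and $\ell=\log(|w|/r)\ge\ell_0$.
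\end{proposition}

\begin{proof}
We may assume that $0\le\ka\le1$ and $r/|w|\le\frac12\min(\eps_0,1)$. We use the coordinate $\ze=w/(|w|\la)=|\ze|e^{i\theta}$, in which $\ast$ is again given by $\ze\mapsto-1/\bar\ze$. Then
\[
s=\ka+|w|(\ze-\ze^{-1}),\qquad\Im s=\rho\sin\theta,\qquad
\rho=|w|(|\ze|+|\ze|^{-1})\ge2\de .
\]
The function $|\ze|^{-1}e^{-\rho}$ is bounded in $L^1\cap L^\infty$ of the $\ze$-plane in terms of $\de$ alone. Hence so is the supremum of the Cauchy transform of any function which it dominates. In (i) and (ii) below, constants depend on $\de$ but not on $x,r$.

\smallskip
\noindent(i) {\em The diagonal solution.} Put
\[
W_p=|w|\Bigl(t_p+c_p+u_p(r/w)-\sum_aa\log|aw|\Bigr)=|w|\bigl(-c_p\ell+O(1)\bigr).
\]
On the sector $|\arg(\pm\ze)|<3\pi/4$ define, with principal branches,
\[
f_p^\pm=e^{W_p\ze+\bar W_p/\ze}\,(\pm\ze)^{-c_ps-n/2}
\prod_{\pm a>0}\frac{\Ga(1+as)}{\sqrt{2\pi}}\prod_{\pm a<0}\frac{\sqrt{2\pi}}{\Ga(-as)}.
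\]
Direct substitution gives $(f_p^\mp)^\ast\,\sk_p\,f_p^\pm=1$. On the upper overlap of the two sectors, the reflection formula gives
\[
f_p^-/f_p^+=\prod_a(1-e^{2\pi i|a|s})^{\sgn a}.
\]
On the lower overlap the same holds with $i$ replaced by $-i$. So $\log(f_p^-/f_p^+)$ is $\ast$-invariant and $O(e^{-\rho})$. Using a partition of unity in $\theta$ and the Cauchy transform, we write it as $\psi_p^+-\psi_p^-$, where $\psi_p^\pm$ is holomorphic on its sector and $|\psi_p^\pm|\le C$.

The functions $\psi_p^\pm+(\psi_p^\mp)^\ast$ agree on the overlaps. They define a bounded $\ast$-invariant holomorphic function on $\C^\ast$, that is, a real constant. We subtract half of this constant from $\psi_p^\pm$. Then $f_p=f_p^\pm e^{\psi_p^\pm}$ is meromorphic on $\C^\ast$, has zeros and poles only for real $\ze$, and $f=\diag(f_p)$ satisfies
\begin{equation}\label{unit}
f^\ast\,\sk\,f=I.
\end{equation}

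\smallskip
\noindent(ii) {\em The triangular correction.} On the sector $|\arg(\pm\ze)|\le\pi/3$, choose a branch of $\log\la$ with $|\arg\la|\le2\pi$, and put $q_p=f_p/(g_{pp}\sE^\pm_{pp})$. By (\ref{triang}) and the reflection formula, all the Gamma functions cancel:
\[
q_p=\mathrm{const}\cdot(\pm\ze)^{-n/2}\exp\bigl(W_p\ze+\bar W_p/\ze+\psi_p^\pm+i\vartheta_ps\bigr),
\]
where $\vartheta_p$ is a bounded real constant. So $q_p$ is holomorphic and has no zeros, and
\[
\log|q_p/q_{p'}|=-\rho\bigl((c_p-c_{p'})\,\ell\cos\theta+O(1)\bigr).
\]
Define a unipotent matrix $U^\pm$ by
\[
fU^\pm=g\,\sE^\pm\diag(q_p),\qquad\text{that is,}\qquad
U^\pm_{p'p}=\frac{\sE^\pm_{p'p}\,q_p}{\sE^\pm_{p'p'}\,q_{p'}}.
\]
For a nonzero off-diagonal entry we have $(c_p-c_{p'})\cos\theta\ge\frac12$, by (\ref{triang}). Where $|\sin\theta|\ge\frac12$ we have $|\Im s|\ge\de$, so that $\sE^\pm_{p'p'}$ is bounded away from zero. In this part of the sector, therefore,
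\begin{equation}\label{small}
\|U^\pm-I\|\le e^{-\rho(\ell/2-C)}.
\end{equation}

Let $\chi(\theta)$ be a cut-off function which is $1$ for $|\sin\theta|\le\frac12$ and $0$ for $|\sin\theta|\ge1/\sqrt2$. Put $U=I+\chi\,(U^\pm-I)$ on the two sectors, and $U=I$ elsewhere. Then
\[
P_0=\hL^{-1}fU
\]
is smooth and invertible on $\C^\ast$. For real $\ze$ this is Corollary \ref{entire}(c), and for other $\ze$ it is true of each factor. We have $P_0^{-1}\pa_{\bar\ze}P_0=U^{-1}\pa_{\bar\ze}U$, which vanishes for $|\sin\theta|<\frac12$. By (\ref{small}) it is $o(1)\cdot|\ze|^{-1}e^{-\rho}$ as $\ell\to\infty$. For large $\ell$, the Neumann series of the Cauchy transform therefore gives a matrix function $V$ with
\[
\pa_{\bar\ze}V=-(U^{-1}\pa_{\bar\ze}U)V,\qquad\sup\|V-I\|=o(1),
\]
uniformly in $x$. Then $P=P_0V$ is holomorphic and invertible on $\C^\ast$.

\smallskip
\noindent(iii) {\em The points $\la=0,\infty$.} In this part $x$ and $r$ are fixed. As $\ze\to\infty$ we have $s=|w|\ze+O(1)$ and $m=w+O(1/\ze)$. By Stirling's formula, $f_p$ is then bounded above and below in modulus by constant multiples of
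\[
\bigl|\exp\bigl(W_p\ze+s(\textstyle\sum_aa\log|aw|-c_p)\bigr)\bigr|,
\]
and hence of $|\exp(st_p+su_p(r/m))|$. By Lemma \ref{wkb}(b), the matrices $(f^{-1}\hL)^{\pm1}$ are bounded as $\ze\to\infty$ with $|\sin\theta|\ge\frac12$. So are $P_0^{\pm1}$.

In the two remaining sectors, which have opening $\pi/3$, the matrices $P_0^{\pm1}$ are holomorphic and bounded on the edges. On the cross-cuts $\Re s\in\frac1{2A}+\Xi$ they are $O(e^{C|\ze|^2})$, by Lemma \ref{wkb}(a) and the explicit formulae for $f$ and $U^\pm$. The Phragm\'en-Lindel\"of principle shows that they are bounded in these sectors too. Hence $P$ extends holomorphically and invertibly to $\la=0$.

By (\ref{Gdef}) and (\ref{unit}), $G_xP_0=(f^{-1}\hL)^\ast U$. The same argument, applied as $\ze\to0$, shows that $G_xP$ extends holomorphically to $\la=\infty$.

\smallskip
\noindent(iv) {\em Conclusion.} The loop $P^\ast G_xP$ is $\ast$-invariant and holomorphic on $\P^1-\{\la=0\}$. It is therefore a constant Hermitian matrix. At $\ze=\pm i$ we have $U=I$, so by (\ref{unit}) this matrix is the value of $V^\ast V$ at $\ze=i$. This is close to $I$, so it is positive definite. As $P\in\La_+$, the loop $G_x$ is positive.
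\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
Take $\de$ and $r_0$ from Proposition \ref{axis}, and then $\ell_0$ from Proposition \ref{far}. The number $\eps_1=\min(r_0,\de e^{-\ell_0})/(1+\de)$ has the required property.
\end{proof}

\section{Second step: The global $tt^\ast$ structure}\label{second}

\begin{theorem}\label{main}
Let $X$ be a Fano manifold which admits a $\C^\ast$-action with finitely many fixed points. Then the small quantum cohomology of $X$, with the Gamma real structure, is pure and polarized at every $t\in H^2(X;\C)$. More generally, $G_x$ is positive for all $\tau$, all $r>0$ and all $x$, and so defines a smooth monopole on $\C\times\R/\Z$.
\end{theorem}

We shall use the continuity method in $r$. The next proposition supplies the closedness.

\begin{proposition}\label{closed}
Suppose that $r_j\to r>0$, and that for each $r_j$ the loop $G_x$ is positive for all $x$. Then the same is true for $r$.
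\end{proposition}

\begin{proof}
By Theorem \ref{weak}, there is a number $R$ such that $G_x$ is positive for $|w|\ge R$ at the limiting value $r$. Write $G_x=P^\ast hP$ at $r_j$. The word \emph{bounded} will mean bounded independently of $j$. On the compact set $R\le|w|\le R+2$, $|\ka|\le3$, the factors converge as $j\to\infty$. So $h^{\pm1}$, $dh$ and $P^{\pm1}$ are bounded there.

Corollary \ref{entire}(b) gives
\[
h(w,\ka)=S(w,0)^\dagger\,h(w,\ka-1)\,S(w,0).
\]
Hence the subharmonic function $\tr\,(h^{-1}h_\ka)^2$ is periodic in $\ka$. By the maximum principle it is bounded on the solid torus $|w|\le R+2$. Thus $-Ch\le h_\ka\le Ch$, and $\pa_\ka\log\tr h$ is bounded.

Put $v(w)=\int_0^1\log\tr h\,d\ka$. As $\log\tr h$ is subharmonic,
\[
v_{w\bar w}\ge-\bigl[\pa_\ka\log\tr h\bigr]_{\ka=0}^{\ka=1}\ge-C.
\]
The maximum principle for $v+C|w|^2$ bounds $v$ from above on $|w|\le R+2$. Together with the bound for $\pa_\ka\log\tr h$, this shows that $h$ is bounded on $|w|\le R+2$, $|\ka|\le3$. The same argument applies to $h^{-1}$.

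On this region, (\ref{yang}) now gives
\[
\Delta\tr h=\tr(h_{\bar w}h^{-1}h_w+h_\ka h^{-1}h_\ka)\ge|dh|^2/C .
\]
Integrating against a cut-off function, we obtain an interior $L^2$ bound for $dh$. The mean value inequality for the subharmonic functions $\tr\,(h^{-1}\pa_eh)^2$ then shows that $dh$ is bounded on $|w|\le R$, $0\le\ka\le1$.

Let $|\la|=1$. The vector field $\la\pa_w+\la^{-1}\pa_{\bar w}$ is real, and by (\ref{lax})
\[
(\la\pa_w+\la^{-1}\pa_{\bar w})P=-(h^{-1}h_\ka+\la h^{-1}h_w)P.
\]
This is a linear o.d.e.\ with bounded coefficients along straight lines, and these lines reach $|w|=R$. So $P^{\pm1}$ are bounded for $|w|\le R$, $0\le\ka\le1$, $|\la|=1$.

Fix such a point $x$, and put $B=h^{1/2}P$. Then $B^{\pm1}$ are bounded on the unit disk. As $B=(B^\ast)^{-1}G_x$, they are bounded on every disk. By Montel's theorem, a subsequence converges to a factorization $G_x=B^\ast B$ at $r$. Periodicity takes care of the remaining points.
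\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the set of $r>0$ for which $G_x$ is positive for all $x$. It contains $(0,\eps_1]$, by Theorem \ref{weak}. For $r$ in a bounded interval, the same theorem gives positivity outside a fixed compact subset of $\C\times\R/\Z$. As positivity is an open condition, our set is open. It is closed by Proposition \ref{closed}, so it is $(0,\infty)$. To obtain the first assertion, let $\tau$ be a lift of $t$, take $r=1$ and $x=0$, and use Corollary \ref{entire}(a).
\end{proof}

\section{Third step: Fibres and complete intersections}\label{third}

In this section all cohomology is non-equivariant.

\begin{theorem}\label{fibre}
Let $X$ be as in Theorem \ref{main}, and let $\pi:X\to\bar X$ be a morphism onto a projective variety. Let $Z$ be a component of a general fibre, and let $H_Z$ be the image of $H^\ast(X)\to H^\ast(Z)$. Then the small quantum cohomology of $Z$, restricted to $H_Z$ and given the Gamma real structure of $Z$, is pure and polarized at every $t\in H^2(Z;\C)\cap H_Z$.
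\end{theorem}

Let us first check that the statement makes sense. By Stein factorization we may assume that the fibres are connected. The normal bundle of $Z$ is trivial, so $Z$ is Fano and its Chern classes are the restrictions of those of $X$. By Deligne's theorem on invariant cycles (\cite{De71}, 4.1.1), $H_Z$ is the subspace of monodromy invariants. It is therefore preserved by the fundamental solution of $Z$, and by the Lefschetz operators $\om,\om^\dagger$ of the class $c_1(Z)$. It consists of classes of type $(k,k)$, and the Hodge-Riemann relations show that the Poincar\'e pairing is nondegenerate on it. So (\ref{Kdef}) defines a loop $G_Z^t$ on $H_Z$, and the assertion is that this loop is positive.

We shall use T. Mochizuki's theorem on the limit mixed twistor structure of a tame harmonic bundle (\cite{Mo07}). In section 3 of \cite{HeSe10} it is formulated for TERP structures, and we need only the following case.

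\smallskip
\noindent{\em Suppose that a variation of pure polarized TERP structures over $0<|y|<1$ extends to a vector bundle on $\C\times\{|y|<1\}$, on which $\la\nabla_{y\pa_y}$ is holomorphic with nilpotent residue. Form the bundle on $\P^1$ defined by the restriction to $y=0$ and the limiting real structure. Then its $j$-th graded piece, for the weight filtration of the residue centred at $0$, is a sum of copies of $\cO(j)$.}

\begin{proof}[Proof of Theorem \ref{fibre}]
Let $k=\dim\bar X$, and let $\eta$ be the pull-back of the class of an ample line bundle. Then $\eta^{k+1}=0$, and $\eta^k=e[Z]$ with $e>0$. As the pairing on $H_Z$ is nondegenerate, $H_Z=H^\ast(X)/\ker\eta^k$. This is the top graded piece, of weight $k$, for the weight filtration of $\eta$.

Lift $t$ to $X$, and consider the parameters $t+\eta\log y$. By Theorem \ref{main} they give a pure polarized variation. Since $\eta$ is nef, $L_0$ extends holomorphically to $y=0$. By the divisor equation, the residue of the connection is the cup product with $\eta$, which commutes with $L_0|_{y=0}$. The limiting bundle on $\P^1$ has the transition function
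\[
G^{\lim}=(L^{\lim})^\ast\,\sK\,L^{\lim},\qquad L^{\lim}=e^{t/\la}L_0|_{y=0}.
\]

Only curves contracted by $\pi$ contribute to $L^{\lim}$. Their moduli spaces map to $\bar X$. In genus zero, the virtual class restricts over a general point of $\bar X$ to the virtual class for $Z$. Replacing $\be$ by $\eta^k\be$ in (\ref{Lzero}), we see that $L^{\lim}$ induces the fundamental solution of $Z$ on $H_Z$. By (\ref{Kdef}), the form $\sK(-\eta/\la)^k$ is $e$ times the pull-back of the form $\sK$ of $Z$. Hence $G^{\lim}(-\eta/\la)^k$ is the pull-back of $eG_Z^t$.

We also have $\eta^\dagger G^{\lim}=\la^{-1}G^{\lim}(-\eta/\la)$. It follows that the quotient of the limiting bundle by $\ker\eta^k$ has the transition function $e\la^{-k}G_Z^t$. By the theorem just quoted, this quotient is a sum of copies of $\cO(k)$. So $G_Z^t$ is pure for every $t$.

The signature of $h$ in (\ref{birk}) is therefore independent of $t$. To compute it, take $t=-\frac\ell2c_1(Z)$, put $n'=\dim Z$, and let $\ell\to\infty$. Then $L_0-I$ is exponentially small, and
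\[
\ell^{d_i+d_j-n'}(G_Z^t)_{ij}\longrightarrow
(-\la)^{n'}(-\la^{-2})^{d_i}\int_Z\phi_i\phi_j\,e^{-c_1(Z)/\la}.
\]
Formula (\ref{weil}) is valid on any compact K\"ahler manifold. Applied to harmonic forms, it shows that the limit is $B^\ast B$, where $B$ is $e^{-\la\om^\dagger}$ acting on $H_Z$. So $G_Z^t$ is positive for large $\ell$, and hence for all $t$.
\end{proof}

\begin{corollary}\label{zero}
Let $Y$ be a projective manifold with a $\C^\ast$-action with finitely many fixed points. Let $E$ be a direct sum of globally generated equivariant vector bundles, each of which has distinct weights at each fixed point. Suppose that $c_1(Y)-c_1(E)$ is ample. Let $Z$ be a component of the zero locus of any transverse section of $E$. Then the conclusion of Theorem \ref{fibre} holds for the image of $H^\ast(Y)\to H^\ast(Z)$.
\end{corollary}

\begin{proof}
After twisting the summands by characters, we may assume that $E$ itself has distinct weights at each fixed point $p$. For each weight which occurs in some $E_p$, choose a general section of $E$ of that weight. The span $V$ of these sections generates every $E_p$. The locus where $V$ fails to generate $E$ is closed, invariant, and contains no fixed point, so it is empty. Hence
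\[
X=\{(z,[v])\in Y\times\P(V): v(z)=0\}
\]
is a projective bundle over $Y$. It has finitely many fixed points, because the weights of $V$ are distinct. With $\eta$ the hyperplane class of $\P(V)$, we have
\[
c_1(X)=c_1(Y)-c_1(E)+(\dim V-\operatorname{rank}E)\,\eta,
\]
so $X$ is Fano.

A general element of $V$ is a transverse section. The zero loci of all transverse sections of $E$ form a smooth projective family over a connected base. So $Z$ can be deformed inside $Y$ to a component of a general fibre of $X\to\P(V)$. Finally, $H^\ast(X)$ is generated by $H^\ast(Y)$ and $\eta$, and $\eta$ vanishes on the fibres. The result follows from Theorem \ref{fibre} and the deformation invariance of Gromov-Witten invariants.
\end{proof}

The section need not be invariant. The condition on the weights is automatic for sums of line bundles. On a Grassmannian, with a general one-parameter subgroup, it also holds for all symmetric and exterior powers of the dual tautological bundle and of the quotient bundle, and for their twists.

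\section{Related results and generalizations}\label{comments}

\noindent{\em Euler's constant}

For $\C P^1$, Theorem \ref{main} gives the global Iwasawa factorization of \cite{DGR10} without any appeal to Painlev\'e theory. It also shows what distinguishes the value $a=4\ga$ of the dressing parameter used there. Take $\tau=0$ and $\phi_1=1$. The weights are $\pm1$, and
\[
G_{11}=-\frac{\pi}{\sin\pi s}\bigl(\Psi_+^\ast\Psi_+-\Psi_-^\ast\Psi_-\bigr),\qquad
\Psi_\pm=\sum_{d\ge0}\frac{r^{2d\pm s}\la^{-2d}}{d!\,\Ga(1\pm s+d)}.
\]
At $s=1$ we have $\Psi_-=\la^{-2}\Psi_+$, so the pole cancels. Replacing $4\ga$ by $a$ multiplies the two terms by $e^{\pm(a-4\ga)s/2}$. The pole at $s=0$ then cancels for every real $a$, in agreement with the one-parameter family of local solutions in \cite{DGR10}. The pole at $s=1$ cancels only for $a=4\ga$.

\bigskip
\noindent{\em Stokes data and difference modules}

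Rescaling $\la$ is equivalent to translating $t$ along $c_1$. Each of the TERP structures in Theorems \ref{main} and \ref{fibre} therefore induces a nilpotent orbit in the sense of \cite{HeSe07}. By a theorem of Mochizuki (\cite{Mo11}) it is then mixed. In particular, the connection needs no ramification at $\la=0$, and its Stokes filtration is compatible with the Gamma real structure, as predicted in \cite{KKP08}. Our proofs did not assume this, nor the semisimplicity of quantum cohomology.

Mochizuki has also established a Kobayashi-Hitchin correspondence between periodic monopoles and difference modules (\cite{Mo22}), and Ferrari and Zhang (\cite{FeZh24}) have discussed its meaning for sigma models. That correspondence starts from the difference module at a single value of $\la$. Here we needed a monopole whose difference modules are those of quantum cohomology for all $\la$ at once, and this is why we started from the twistor data.

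\bigskip
\noindent{\em Other Fano manifolds}

The Fano condition makes the shift operators polynomial, and makes the region of Theorem \ref{weak} contain a neighbourhood of $w=\infty$ for every $r$. The finiteness of the fixed point set makes the problem at $w=\infty$ diagonal. For a general $\C^\ast$-action, one would expect the diagonal solution in Proposition \ref{far} to be replaced by the $tt^\ast$ structures of the fixed components. We have not proved this. Nor does our method reach the non-ambient cohomology of the manifolds in section \ref{third}, or a Fano manifold which is not known to occur in a family of the kind considered there.

\end{document}
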